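\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=30mm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\A}{\mathscr A}
\newcommand{\B}{\mathscr B}
\newcommand{\Al}{\mathscr A^{\upharpoonright}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\arr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sal}{Sal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\tl}{tl}

\title{A Garside category for toric arrangements\\ and the $K(\pi,1)$ property}
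\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a toric version of Deligne's theorem on simplicial arrangements: if a complexified toric arrangement and its irreducible restrictions of rank two are simplicial, then its complement is a $K(\pi,1)$. The proof exhibits a cover of the complement as a homotopy retract of the classifying space of an explicit Garside category.

It follows that the fundamental group is torsion free and has solvable word problem.
\end{abstract}

\section*{Introduction}

A \emph{toric arrangement} is a finite family of level sets of characters of a complex torus. Since the work of De Concini and Procesi \cite{DP}, the aim of the subject has been to find toric counterparts of the main theorems on hyperplane arrangements. Much of this has been done. Moci and Settepanella \cite{MS} and d'Antonio and Delucchi \cite{dD} constructed a toric Salvetti complex, and \cite{dD} derives from it a presentation of the fundamental group. Complements of complexified toric arrangements are minimal \cite{dD2}, and their cohomology has a presentation of Orlik--Solomon type \cite{CDDMP}.

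One counterpart has been missing. Deligne \cite{Del} proved that a finite real central arrangement whose chambers are simplicial cones has aspherical complexified complement. His proof depends on the chamber opposite to a given one. A toric arrangement lifts to an infinite affine arrangement, where no such chamber exists.

The known asphericity theorems use other kinds of structure. Bibby and Delucchi \cite{BD} treat supersolvable toric arrangements by fibrations. The toric arrangements of root systems are aspherical by the theorem of Paolini and Salvetti \cite{PS} on affine Artin groups, which builds on work of McCammond and Sulway \cite{McS}. A recent preprint \cite{OAI} proves the $K(\pi,1)$ conjecture for all Artin groups. Both proofs start from a Coxeter group. In dimension two there is Falk's weight test \cite{Falk}. Goldman and Huang \cite{GH} use injective metrics to treat affine arrangements whose local equations come from a prescribed list. Their theorem holds in dimension at most four, and in general it depends on a conjecture about Artin groups of type $D_n$.

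We give a criterion that, like Deligne's, involves only the shape of the chambers. Call a complexified toric arrangement \emph{strongly simplicial} if it cuts the compact torus into simplices, and if each of its restrictions to a two-dimensional quotient torus with at least three directions cuts that torus into triangles. Our first main result (Theorem \ref{thm:main}) is that
\begin{center}
\emph{the complement of a strongly simplicial toric arrangement is a $K(\pi,1)$.}
\end{center}
This covers every simplicial toric arrangement of dimension two. It contains the theorem of Paolini and Salvetti, with a proof that does not distinguish Lie types. In every dimension $n\ge2$ it also applies to infinitely many arrangements that are not reflection arrangements (Example \ref{ex:new}). Periodicity is not needed in the proof. The condition in rank two is not automatic, however, and we do not decide whether it can be dropped. Theorem \ref{thm:lattice} shows that it is exactly what our method requires.

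The method is to embed the set of chambers in a larger set of \emph{states}, in which every element has an opposite and the interval between the two is a lattice. Deligne's argument then applies and produces an aspherical complex. This complex has a larger fundamental group than we want, but the states are chosen so that it retracts onto the complement of the lifted arrangement. Our second main result (Theorem \ref{thm:group}) draws the consequences for the fundamental group, among them a solution of the word problem.

Several ideas come from earlier work. For an affine reflection arrangement, the interval based at a chamber is Dyer's extended weak order \cite{Dyer}, which Barkley and Speyer described \cite{BS1} and proved to be a lattice \cite{BS2}. We need compatible intervals at all the other states too, and we cannot use root systems. The local approach to the lattice property goes back to Bj\"orner, Edelman and Ziegler \cite{BEZ}. The idea of enlarging a group in order to repair a failure of the lattice property is due to McCammond and Sulway \cite{McS}, who work with noncrossing partitions. The passage from lattices to asphericity is standard Garside theory \cite{Del,CMW,Gar}.

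Section \ref{sec:background} collects what we need about hyperplane arrangements. Section \ref{sec:toric} introduces strongly simplicial arrangements and studies their restrictions. In Section \ref{sec:complex} we construct the complex and prove Theorem \ref{thm:main}. Section \ref{sec:fg} treats the fundamental group.

\section{Background}\label{sec:background}

\subsection{Arrangements of hyperplanes}

Let $\B$ be a locally finite arrangement of affine hyperplanes in $V=\R^n$, and let $M(\B)\subseteq V+\ii V$ be the complement of the complexified hyperplanes. Faces are relatively open, and $E\le E'$ means that $E$ lies in the closure of $E'$. A \emph{wall} of a chamber is a hyperplane spanned by one of its facets.

The \emph{Salvetti poset} $\Sal(\B)$ consists of the pairs $[E,C]$ with $C$ a chamber and $E\le C$. We have $[E',C']\le[E,C]$ if $E\le E'$ and no hyperplane containing $E'$ separates $C$ from $C'$. Choose a point $a_E$ in every face $E$.

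\begin{prop}[Salvetti \cite{Sal}]\label{prop:sal}
The map $s$ from the order complex of $\Sal(\B)$ to $M(\B)$ that is affine on simplices and sends $[E,C]$ to $a_E+\ii(a_E-a_C)$ is a homotopy equivalence.
\end{prop}

Our map is the complex conjugate of the usual one. We also use the carrier lemma \cite[Lemma 10.1]{Bj}. Suppose that each simplex of a simplicial complex is assigned a weakly contractible subspace of a space $Y$, compatibly with inclusions. Then there is a map to $Y$ sending each simplex into its subspace, and any two such maps are homotopic.

\subsection{Orientations}

An \emph{orientation} $\sigma$ of $\B$ chooses for each $H\in\B$ an affine form $\sigma_H$ with zero set $H$, up to a positive factor. We identify a chamber with the orientation whose forms are positive on it. The set of hyperplanes on which two orientations differ is denoted $S(\sigma,\tau)$.

We call $\sigma$ \emph{consistent} if no three of its forms have a vanishing positive combination. Chambers and their negatives are consistent. A set $U\subseteq\B$ is \emph{$\sigma$-closed} if $H''\in U$ whenever $\sigma_{H''}$ is a positive combination of $\sigma_H$ and $\sigma_{H'}$ with $H,H'\in U$. If $\tau$ is consistent, then $S(\sigma,\tau)$ is $\sigma$-closed. Intersections of $\sigma$-closed sets are $\sigma$-closed.

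We call $\B$ \emph{tight} if any two non-parallel walls $H,H'$ of a chamber $c$ meet in a face of $c$ of codimension two. In that case $c_{H''}$ is a positive combination of $c_H$ and $c_{H'}$ for every other hyperplane $H''\supseteq H\cap H'$ of $\B$.

\begin{lemma}\label{lem:greatest}
Let $\B$ be tight, $\sigma$ consistent and $U$ $\sigma$-closed. Let $L$ be the set of chambers $c$ with $S(\sigma,c)\subseteq U$, ordered by inclusion of the sets $S(\sigma,c)$. Assume that no $c\in L$ has two parallel walls in $U\setminus S(\sigma,c)$. Then a maximal element of $L$ is its greatest element.
\end{lemma}

\begin{proof}
Let $m$ be maximal. We claim that if $w\le m$, and $w'\in L$ is obtained from $w$ by crossing a wall $H'\notin S(\sigma,w)$, then $w'\le m$. We use induction on $|S(w,m)|$.

Maximality excludes $w=m$. So some wall $H$ of $w$ separates it from $m$, and $H\in U\setminus S(\sigma,w)$. If $H=H'$ we are done. Otherwise $H$ and $H'$ are not parallel and meet in a face of $w$. Every hyperplane through this face lies outside $S(\sigma,w)$ by consistency, and in $U$ by closedness. So the gallery that starts at $w$, crosses $H$ and goes halfway around the face is increasing in $L$. Its second chamber is below $m$, and by induction so are the following ones. The last one is above $w'$, which proves the claim.

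Crossing a wall in $S(\sigma,w)$ decreases $w$. Since $L$ is the set of chambers in a convex set, each of its elements is joined to $m$ by a gallery in $L$. Hence each is below $m$.
\end{proof}

\subsection{Cones}

Let $\Phi$ be a finite spanning set of pairwise non-proportional nonzero linear forms on $V$. The faces of the arrangement $\{\ker\alpha\}_{\alpha\in\Phi}$ will be called the \emph{cones} of $\Phi$. We identify a cone $F$ with its sign vector $(F_\alpha)\in\{+,-,0\}^\Phi$. The sets $Z(F)=\{\alpha:F_\alpha=0\}$ are the \emph{flats} of $\Phi$, that is, its intersections with linear subspaces of $V^*$. We write $\Psi^\perp\subseteq V$ for the common kernel of a flat $\Psi$. If $F$ is a cone of $\Phi$ and $G$ is a cone of $Z(F)$ or of $\Phi$, then the sign vector $F\circ G$, equal to $G$ on $Z(F)$ and to $F$ elsewhere, is a cone of $\Phi$.

The \emph{components} of a flat are the blocks of its finest partition into sets with independent spans. A sign vector $\eps\in\{\pm\}^\Phi$ \emph{splits} a set $\Psi\subseteq\Phi$ if the spans of $\{\alpha\in\Psi:\eps_\alpha=+\}$ and $\{\alpha\in\Psi:\eps_\alpha=-\}$ are independent. For a flat this means that $\eps$ is constant on each component. In that case $\eps$ splits every subset of $\Psi$, and the entrywise product $\eps G$ is a cone of $\Psi$ whenever $G$ is.

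We call $\Phi$ \emph{simplicial} if all its cones are simplicial. Then every flat $\Psi$ is simplicial as a set of forms on $V/\Psi^\perp$.

\begin{lemma}\label{lem:cones}
Let $\Phi$ be simplicial.
\begin{enumerate}[(a)]
\item Let $\Psi$ be a flat and $\alpha\in\Psi$. If $\{\alpha,\beta\}$ is a flat for every $\beta\in\Psi$, then $\{\alpha\}$ is a component of $\Psi$.
\item Let $R_1,R_2$ be distinct facets of a cone $R$, and let $R_{12}$ be their common facet. Put
\[
N_j=Z(R_j)\setminus Z(R),\qquad N=Z(R_{12})\setminus Z(R),\qquad N_0=N\setminus(N_1\cup N_2),
\]
and suppose that the forms in $N$ are positive on $R$. Then every $\gamma\in N_0$ is a nonnegative combination of elements of $N_1\cup N_2$ that involves both $N_1$ and $N_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Work in $V/\Psi^\perp$. Take an open cone $P$ of $\Psi$ with walls $\ker\alpha$, $\ker\beta_1,\dots,\ker\beta_r$, where $\beta_j>0$ on $P$. No third hyperplane contains $\ker\alpha\cap\ker\beta_j$. So the neighbour $P'$ of $P$ across $\ker\alpha$ has these walls too, and being simplicial it has no others. Thus $\{\beta_1>0,\dots,\beta_r>0\}$ is the union of $P$, $P'$ and their common facet. A form in $\Psi\setminus\{\alpha\}$ has no zero on this set, so it vanishes on the line $\bigcap_j\ker\beta_j$. The form $\alpha$ does not.

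(b) We may assume $\Phi=Z(R_{12})$, so that $R$ has dimension two. Let $v$ be a generic point at which all forms of $N_1\cup N_2$ are negative. Let $P$ be the open cone that is negative on $N$ and has the signs of $v$ on $Z(R)$. It is simplicial and has $-R$ as a face. So exactly two of its walls do not contain $-R$, and they contain $-R_1$ and $-R_2$ respectively. They therefore come from $N_1$ and $N_2$. Hence no wall of $P$ separates it from $v$, so $v\in P$ and $\gamma(v)<0$. By Farkas' lemma $\gamma$ is a nonnegative combination of $N_1\cup N_2$. Both sets are involved, because $\gamma$ vanishes on neither $R_1$ nor $R_2$.
\end{proof}

\section{Toric arrangements}\label{sec:toric}

We use the notation of \cite{dD}. Let $\Lambda$ be a lattice of rank $n$ and $T_\Lambda=\Hom(\Lambda,\C^*)$. A \emph{complexified toric arrangement} is a finite set $\A$ of pairs $(\chi,a)$, with $\chi\in\Lambda$ nontrivial and $a\in S^1$. Its complement $M(\A)$ is obtained from $T_\Lambda$ by removing the hypersurfaces $\{\chi=a\}$. We assume that the characters of $\A$ span $\Lambda\otimes\R$.

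\subsection{Covering spaces}

Under the exponential map $\A$ lifts to a periodic arrangement $\Al$ in $V=\Hom(\Lambda,\R)$, and $M(\Al)\to M(\A)$ is a covering with deck group $\Z^n$. The lift is an arrangement of the following kind.

\begin{defi}
A \emph{grid} is an arrangement
\[
\B=\bigl\{\{\alpha=l\}:\alpha\in\Phi,\ l\in\Sigma_\alpha\bigr\},
\]
where $\Phi$ is a finite spanning set of pairwise non-proportional nonzero linear forms, and each $\Sigma_\alpha\subseteq\R$ is closed, discrete and unbounded in both directions. We call $\alpha$ the \emph{direction} of $\{\alpha=l\}$. The grid is \emph{simplicial} if its chambers are simplices.
\end{defi}

Replacing $\alpha$ by $-\alpha$ and $\Sigma_\alpha$ by $-\Sigma_\alpha$ affects none of our constructions, and we do so freely.

\subsection{Restriction}

For a flat $\Psi\subseteq\Phi$, let $\B_\Psi$ consist of the hyperplanes with direction in $\Psi$. It is a grid in $V/\Psi^\perp$. We usually regard its chambers as subsets of $V$; they are bounded modulo $\Psi^\perp$. The grid $\B_\Psi$ is the product of the grids $\B_Y$ over the components $Y$ of $\Psi$. If $\B=\Al$, then $\B_\Psi$ is the lift of the restriction $\A_\Gamma=\{(\chi,a)\in\A:\chi\in\Gamma\}$ of \cite{dD}, where $\Gamma$ is the set of characters in the span of $\Psi$.

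\begin{defi}\label{def:strong}
A grid $\B$ is \emph{strongly simplicial} if it is simplicial and $\B_\Theta$ is simplicial for every flat $\Theta$ of rank two with at least three elements. A toric arrangement $\A$ is (strongly) simplicial if $\Al$ is.
\end{defi}

\begin{ex}
In dimension two every simplicial grid is strongly simplicial. The reflection arrangement of an irreducible affine Weyl group is strongly simplicial, because each $\B_\Theta$ in the definition is again an irreducible affine reflection arrangement.
\end{ex}

\begin{ex}\label{ex:new}
Let $n\ge2$, choose arbitrary subsets $J_1,\dots,J_n\subseteq\frac12+\Z$, and consider the grid
\[
x_j\pm x_k\in\Z\quad(j<k),\qquad x_j\in\Z\cup J_j .
\]
If all $J_j$ are empty, this is the reflection arrangement $\widetilde B_n$, with alcove $0<x_1<\dots<x_n<1-x_{n-1}$. Its reflection group permutes the hyperplanes $x_j\in\frac12+\Z$. The only one that meets the alcove is $x_n=\frac12$. It contains a face of codimension two, so it cuts the alcove into two simplices. The grid is therefore simplicial for every choice of the $J_j$. Each $\B_\Theta$ in Definition \ref{def:strong} is of type $\widetilde A_2$ or belongs to the same family with $n=2$, so the grid is strongly simplicial.

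The periodic members are lifts of the toric arrangements
\[
(t_jt_k^{\pm1})^q=1,\qquad t_j^q=1,\qquad t_j\in T_j,
\]
where $q\ge1$ and the $T_j$ are arbitrary sets of $q$-th roots of $-1$. They fall into infinitely many affine equivalence classes, since the spacing of the hyperplanes in direction $x_1$ can have arbitrarily long period. At the point $(\frac12,\dots,\frac12)$ one sees the arrangement $D_n$ together with an arbitrary set of coordinate hyperplanes. For $n\ge3$ and a proper nonempty set, this is not among the local types allowed in \cite{GH}.
\end{ex}

\begin{ex}\label{ex:not}
The grid $x_j\pm x_k\in\Z$, $x_1\in\Z$ in $\R^3$ is simplicial, by the same argument applied to $\widetilde D_3$. It is not strongly simplicial: its restriction to the coordinates $x_1,x_2$ has three directions and a square chamber centred at $(\frac12,0)$.
\end{ex}

The hypothesis of Theorem \ref{thm:main} will be used only through the next proposition.

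\begin{prop}\label{prop:structure}
Let $\B$ be a simplicial grid and $\Psi$ a flat.
\begin{enumerate}[(a)]
\item The set $\Phi$ is simplicial.
\item The arrangement $\B_\Psi$ is tight.
\item If $\B$ is strongly simplicial and a chamber of $\B_\Psi$ has two walls of direction $\alpha$, then $\{\alpha\}$ is a component of $\Psi$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\B$ is tight, Lemma \ref{lem:greatest} applies to it.

(a) Let $P$ be an open cone. Assume that all forms are positive on $P$, and let $\Pi\subseteq\Phi$ define its walls. Thus $\Pi$ spans the extreme rays of the convex cone generated by $\Phi$. Orient $\{\alpha=l\}$ by $\alpha-l$. This orientation $\sigma$ is consistent, and of two parallel walls of a chamber $c$ one lies in $S(\sigma,c)$.

Choose $l_\alpha\in\Sigma_\alpha$ for $\alpha\in\Pi$. For $\Pi'\subseteq\Pi$, let $U(\Pi')$ consist of all hyperplanes except the $\{\alpha=l\}$ with $\alpha\in\Pi'$ and $l\le l_\alpha$. It is $\sigma$-closed because the elements of $\Pi'$ are extreme. The corresponding set $L(\Pi')$ consists of the chambers in
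\[
Q(\Pi')=\{\alpha>l_\alpha\text{ for all }\alpha\in\Pi'\}.
\]
Every form of $\Phi$ is bounded below on $Q(\Pi)$, so $L(\Pi)$ has a maximal element $m$. By maximality, the walls of $m$ outside $S(\sigma,m)$ are the hyperplanes $\{\alpha=l_\alpha\}$ for $\alpha$ in some subset $\Pi'\subseteq\Pi$. As $m$ is a bounded simplex, $|\Pi'|\le n$. Now $m$ is also maximal in $L(\Pi')$, hence greatest there. So each $\alpha\in\Pi$ is bounded below by $l_\alpha$ on $Q(\Pi')$, and is a nonnegative combination of $\Pi'$. This gives $\Pi=\Pi'$, so $P$ is simplicial.

(b) Let $H,H'$ be non-parallel walls of a chamber $c$ of $\B_\Psi$. Choose chambers $D,D'$ of $\B$ inside the neighbours of $c$ across $H$ and $H'$. Choose $f\in\Psi^\perp$ at which no form outside $\Psi$ vanishes. Take a chamber $C\subseteq c$ of $\B$ far in the direction $-f$, and put $U_0=S(C,D)\cup S(C,D')$. Then $C_{H''}$ strictly decreases along $f$ for each $H''\in U_0\setminus\{H,H'\}$.

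Let $U$ consist of the hyperplanes $H''$ such that $C_{H''}$ is a nonnegative combination of the forms that $C$ assigns to $U_0$. It is $C$-closed. Its members in $\B_\Psi$ have forms constant along $f$, so they contain $H\cap H'$. Starting beyond $H$ and $H'$ and moving far along $f$, we find a chamber $C'$ with $U_0\subseteq S(C,C')$, and hence $U\subseteq S(C,C')$. So $U$ is finite. The assumption of Lemma \ref{lem:greatest} holds for $\sigma=C$, since $C'$ cannot lie beyond two parallel walls of one chamber. We obtain a chamber $D''$ with $H,H'\in S(C,D'')\subseteq U$.

Delete from $\B_\Psi$ the hyperplanes through $H\cap H'$, and let $O$ be the chamber of the remaining arrangement that contains $c$. It contains $C,D,D',D''$, so it meets all four quadrants defined by $H$ and $H'$. Being convex, it meets $H\cap H'$. The set $O\cap H\cap H'$ is the required face of $c$.

(c) Let $\beta\in\Psi\setminus\{\alpha\}$, and let $\Theta$ be the flat spanned by $\alpha$ and $\beta$. The chamber of $\B_\Theta$ containing the given one has two parallel walls, so it is not a triangle. Hence $\Theta=\{\alpha,\beta\}$, and Lemma \ref{lem:cones}(a) applies.
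\end{proof}

\section{The Garside complex}\label{sec:complex}

Fix a grid $\B$. We first consider one direction $\alpha$. A \emph{gap} is a component of $\R\setminus\Sigma_\alpha$, and we number the gaps increasingly by the integers. A \emph{position} is a gap or one of the symbols $\pm\infty$. A \emph{local state} is a pair $u=(p,e)$ of a position and a sign, and its \emph{opposite} is $\bar u=(p,-e)$. The local state $u$ orients $\{\alpha=l\}$ by the form
\[
e\cdot\sgn(p-l)\cdot(\alpha-l),
\]
where $\sgn(p-l)$ records the side of $l$ on which $p$ lies. Distinct local states give distinct orientations, and $\bar u$ gives the negative of the orientation of $u$.

We write $(p,e)\to(q,e')$ in the following cases:
\begin{enumerate}[(i)]
\item $p$ is a gap, and $q$ is a gap or $e'=e$;
\item $p$ is infinite, and either $q=p$, or $q$ is a gap and $e'=-e$.
\end{enumerate}
Order the set $I(u)=\{v:u\to v\}$ by inclusion of the sets $S(u,v)$. If $u=(p,e)$ with $p$ a gap, then $I(u)$ consists of the chain
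\begin{equation}\label{eq:finite}
(p,e)<(p+1,e)<\dots<(+\infty,e)<\dots<(p-1,-e)<(p,-e)
\end{equation}
and its mirror image through $(-\infty,e)$. The two chains share their endpoints, and there are no other relations between them. If $u=(+\infty,e)$, then $I(u)$ is the chain
\begin{equation}\label{eq:infinite}
(+\infty,e)<\dots<(q,-e)<(q+1,-e)<\dots<(+\infty,-e),
\end{equation}
and for $u=(-\infty,e)$ it is the mirror image.

\begin{defi}[States]
A \emph{state} is a triple $x=(F,c,\eps)$, where $F$ is a cone of $\Phi$, $c$ is a chamber of $\B_{Z(F)}$, and $\eps\in\{\pm\}^\Phi$ satisfies:
\begin{enumerate}[(i)]
\item $\eps$ splits $Z(F)$;
\item $\eps F$ is a cone of $\Phi$.
\end{enumerate}
Its local states are $x_\alpha=(p_\alpha,\eps_\alpha)$, where $p_\alpha$ is the gap containing $\alpha(c)$ if $F_\alpha=0$, and $p_\alpha=F_\alpha\cdot\infty$ otherwise. They determine $x$ and make it an orientation of $\B$. The \emph{opposite} of $x$ is the state $\bar x=(F,c,-\eps)$.

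We write $x\to y$ if $x_\alpha\to y_\alpha$ for all $\alpha$. The \emph{interval} $I(x)$ is the set of states $y$ with $x\to y$, ordered by inclusion of the sets $S(x,y)$.
\end{defi}

The interval $I(x)$ has least element $x$ and greatest element $\bar x$. A chamber $C$ of $\B$ is identified with the state $(0,C,+)$. The pair $(F,c)$ should be thought of as the convex subset $c+\ii F$ of $M(\B)$. The signs $\eps$ are extra data, which the retraction will forget.

\begin{defi}[Garside complex]
The complex $K=K(\B)$ is the $\Delta$-complex whose $k$-simplices are the sequences of states $(x_0,\dots,x_k)$ with $x_0<x_1<\dots<x_k$ in $I(x_0)$. Faces are obtained by deleting entries.
\end{defi}

Lemma \ref{lem:germ} below shows that deleting $x_0$ leaves a simplex. Here is the main theorem.

\begin{thm}\label{thm:main}
Let $\B$ be a strongly simplicial grid. Then every component of $K(\B)$ is aspherical, and $M(\B)$ is a homotopy retract of $K(\B)$. In particular, $M(\B)$ is a $K(\pi,1)$, and so is the complement of every strongly simplicial toric arrangement.
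\end{thm}

We begin with two facts that hold for every grid.

\begin{lemma}\label{lem:germ}
Let $x\to y$.
\begin{enumerate}[(a)]
\item We have $\bar x\to\bar y$ and $y\to\bar x$, and $S(y,\bar x)=\B\setminus S(x,y)$.
\item The part of $I(x)$ above $y$ and the part of $I(y)$ below $\bar x$ are the same poset. For $z$ in it, $S(x,z)=S(x,y)\sqcup S(y,z)$.
\item If $S(x,y)$ is finite, then $x$ and $y$ have the same cone and the same signs.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to check this for local states $u\to v$. Parts (a) and (c) are immediate, and so is (b) when $v\in\{u,\bar u\}$. Otherwise $v$ lies on just one maximal chain of $I(u)$. By \eqref{eq:finite} and \eqref{eq:infinite}, the segment of that chain from $v$ to $\bar u$ is a proper initial segment of a maximal chain of $I(v)$.
\end{proof}

Consequently, the simplices of $K$ are the sequences $x_0\to\dots\to x_k$ in which the sets $S(x_{j-1},x_j)$ are nonempty and pairwise disjoint.

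\begin{lemma}\label{lem:consistent}
Every state $x=(F,c,\eps)$ is a consistent orientation.
\end{lemma}

\begin{proof}
Three hyperplanes with dependent forms have either one direction or three distinct directions in a flat of rank two. In both cases $\eps$ takes a single value $e$ on those of the directions that lie in $Z(F)$; put $e=+$ if there are none. Take $a\in c$ and $r\in\eps F$. On the three hyperplanes, $x$ is $e$ times the orientation that is positive at $a+ter$, for large $t$.
\end{proof}

\subsection{The lattice property}

\begin{thm}\label{thm:lattice}
Let $\B$ be a simplicial grid. The intervals $I(x)$ are all lattices if and only if $\B$ is strongly simplicial. In that case they are complete lattices.
\end{thm}

In the next four lemmas $\B$ is strongly simplicial.

\begin{lemma}\label{lem:chains}
Every nonempty chain in $I(x)$ has an upper bound $y$ such that $S(x,y)$ is the union of the sets $S(x,y')$ over the members $y'$ of the chain.
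\end{lemma}

\begin{proof}
There are countably many states and finitely many pairs $(F,\eps)$. So we may assume that the chain is a weakly increasing sequence $(F,c_k,\eps)$. For $\alpha\in Z(F)$ the gap of $c_k$ is eventually constant or tends to $\pm\infty$. Put $G_\alpha=0$ or $G_\alpha=\pm$ accordingly.

Choose $a_k\in c_k$. We can write $a_k=b_k+v_k$, with $b_k$ bounded and $\alpha(v_k)=0$ whenever $G_\alpha=0$. For large $k$ the vector $v_k$ has sign vector $G$ on $Z(F)$, so $G$ is a cone of $Z(F)$. Let $d$ be the chamber of $\B_{Z(G)}$ that eventually contains $c_k$. Since $\eps(F\circ G)=(\eps F)\circ(\eps G)$ is a cone, $y=(F\circ G,d,\eps)$ is a state. By \eqref{eq:finite} and \eqref{eq:infinite} it has the required properties.
\end{proof}

\begin{lemma}\label{lem:stratum}
Let $L$ be the set of common lower bounds of a nonempty family in $I(x)$, and let $m=(F,c,\eps)$ be maximal in $L$. Then every element of $L$ of the form $(F,d,\eps)$ is below $m$.
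\end{lemma}

\begin{proof}
Put $\Psi=Z(F)$. For each chamber $d$ of $\B_\Psi$, the state $(F,d,\eps)$ lies in $I(x)$ and agrees with $m$ outside $\Psi$. Let $\sigma$ be the orientation of $\B_\Psi$ obtained from $x$ by multiplying the forms of direction $\alpha$ by $\eps_\alpha$. Let $U$ be the intersection of $\B_\Psi$ with all the sets $S(x,y)$, for $y$ in the family. Then $(F,d,\eps)\in L$ if and only if $S(\sigma,d)\subseteq U$.

Three hyperplanes of $\B_\Psi$ with dependent forms have their directions in one component, where $\eps$ is constant. So by Lemma \ref{lem:consistent}, $\sigma$ is consistent and $U$ is $\sigma$-closed. Since $\B_\Psi$ is tight, it remains to check the assumption of Lemma \ref{lem:greatest} on parallel walls.

Suppose that $d$ has two walls of direction $\alpha$ in $U\setminus S(\sigma,d)$, bounding the gap $p$. The orientation of these two walls forces $x_\alpha=(p,\eps_\alpha)$, and $y_\alpha=\bar x_\alpha$ for every $y$ in the family. By Proposition \ref{prop:structure}(c), $\{\alpha\}$ is a component of $\Psi$. Replacing $m_\alpha$ by $\bar x_\alpha$ therefore gives a state, which lies in $L$. It is strictly above $m$, because $m_\alpha$ has sign $\eps_\alpha$. This is a contradiction.
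\end{proof}

We now describe the small elements of $I(z)$, for a state $z=(F,c,\eps)$. Put $\Psi=Z(F)$ and $R=\eps F$. For $N\subseteq\Phi$, let $\eps^N$ be $\eps$ with the entries in $N$ negated, and let $F^N$ be $F$ with the entries in $N$ set to zero. The following elements of $I(z)\setminus\{z\}$ are called \emph{elementary}.
\begin{enumerate}[(i)]
\item The \emph{crossing} of a wall $H$ of $c$ is $(F,c',\eps)$, where $c'$ is the neighbour of $c$ across $H$.
\item Let $R'$ be a facet of $R$ and $N=Z(R')\setminus\Psi$. The \emph{jump} at $R'$ is $(F,c,\eps^N)$. It is a state because $\eps^NF=R'\circ(-R)$.
\item With the same notation, suppose that $F^N$ is a cone and $\eps^N$ splits $Z(R')$. An \emph{entry} at $R'$ is a triple $(F^N,d,\eps^N)$ with $d\subseteq c$ a chamber of $\B_{Z(R')}$. It is a state because $\eps^NF^N=R'$.
\end{enumerate}
Jumps and entries differ from $z$ exactly in the directions of $N$. There the jump is at the top of the chain $I(z_\alpha)$, and an entry is in its interior. If entries at $R'$ exist, each generic point $a\in c$ determines the one with $a\in d$. By \eqref{eq:infinite}, moving $a$ far in the direction $-F$ makes this entry smaller than any given entry at $R'$.

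\begin{lemma}\label{lem:atoms}
Every $y=(G,d,\eta)\in I(z)\setminus\{z\}$ is above an elementary element.
\end{lemma}

\begin{proof}
Suppose first that $y$ differs from $z$ on a component $Y$ of $\Psi$. We find a wall of $c$ in $S(z,y)$; its crossing is then below $y$. Let $c_Y$ be the factor of $c$ in $\B_Y$, a bounded polytope. If $G$ does not vanish on $Y$, then the form of some wall of $c_Y$ decreases along $G$. The direction $\alpha$ of this wall has $y_\alpha=(G_\alpha\cdot\infty,\eps_\alpha)$, so the wall lies in $S(z,y)$. If $G$ vanishes on $Y$, then $\eta$ is constant on $Y$, and $d$ lies in a chamber $d_Y$ of $\B_Y$. If $\eta=\eps$ on $Y$, take a wall separating $c_Y$ from $d_Y$. If $\eta=-\eps$ on $Y$, take a wall of $c_Y$ that does not separate them; it exists because $c_Y$ is bounded.

Now suppose that $y$ agrees with $z$ on $\Psi$. For $\alpha\notin\Psi$ we have $G_\alpha\in\{F_\alpha,0\}$, and $\eta_\alpha=-\eps_\alpha$ exactly when $y_\alpha\neq z_\alpha$. Since $\eta$ splits $Z(G)$, the sign vector $\eta F=(\eta G)\circ(\eta F|_{Z(G)})$ is a cone. Like $R$, it is open in $\Psi^\perp$, and it differs from $R$. So the span of some facet $R'$ of $R$ separates the two. That is, $\eta=-\eps$ on $N=Z(R')\setminus\Psi$.

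If $N\cap Z(G)=\emptyset$, the jump at $R'$ is below $y$. Otherwise the flat $Z(G)$ contains $Z(R')$. Then $\eps^N$ splits $Z(R')$, because it equals $\eta$ there. On $Z(G)$ we have $F^N=\eps R'=-\eta R'$, which is a cone of $Z(G)$. Elsewhere $F^N=G$. So $F^N$ is a cone and entries at $R'$ exist. The one whose chamber contains $d$ is below $y$.
\end{proof}

\begin{lemma}\label{lem:local}
For $y,y'\in I(z)\setminus\{z\}$ there are elementary $v\le y$ and $v'\le y'$ that have a join in $I(z)$.
\end{lemma}

\begin{proof}
Choose elementary $v\le y$ and $v'\le y'$. We are free to replace entries by smaller ones.

\emph{Two crossings, of walls $H\ne H'$.} If both walls have direction $\alpha$, then $(F,c,\eps^{\{\alpha\}})$ is a state by Proposition \ref{prop:structure}(c), and it is the join by \eqref{eq:finite}. Otherwise $H$ and $H'$ meet in a face of $c$. Let $c^*$ be the chamber opposite to $c$ at this face. For every upper bound $u$ of $v$ and $v'$ the set $S(z,u)$ is $z$-closed, so it contains $S(c,c^*)$. Thus $(F,c^*,\eps)$ is the join.

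\emph{The crossing $v$ of $H$, and a jump or entry $v'$.} If $v'$ is an entry, define it by a point close to a generic point of the facet of $c$ on $H$, far in the direction $-F$. In both cases $H$ is now a wall of the chamber of $v'$. Crossing it gives a state $w$ with $S(z,w)=S(z,v')\cup\{H\}$, and $w$ is the join.

\emph{Jumps or entries at the same facet.} These have an elementary common lower bound, which we take for both $v$ and $v'$.

It remains to treat jumps or entries at distinct facets $R_1,R_2$. We use the notation of Lemma \ref{lem:cones}(b), with the forms in $N$ positive on $R$. For $u=(G,d,\eta)\in I(z)$ and $\alpha\in N$, the cone $\eta G$ has sign $+$ at $\alpha$ if $u_\alpha=z_\alpha$, sign $-$ if $u_\alpha=\bar z_\alpha$, and sign $0$ otherwise. So Lemma \ref{lem:cones}(b) gives:
\begin{itemize}
\item[$(*)$] An upper bound of $v$ and $v'$ differs from $z$ in every direction of $N$. If $v'$ is a jump, the upper bound agrees with $\bar z$ on $N_0\cup N_2$.
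\end{itemize}

\emph{Distinct facets, with a jump.} Say $v'$ is the jump at $R_2$, and write $v=(F',c',\eps^{N_1})$. Then $w=(F',c',\eps^N)$ is a state. Indeed, $\eps^N=\eps^{N_1}$ on $Z(F')$, and $\eps^NF'$ equals $R_{12}\circ(-R)$ or $R_{12}\circ(-R_1)$. By $(*)$, $w$ is the join.

\emph{Distinct facets, with two entries.} We may assume that $v$ and $v'$ are determined by the same generic point $a\in c$. The cones $F^{N_1}$ and $F^{N_2}$ are facets of the simplicial cone $F$. Hence $F^N$ is a cone, and $\eps^NF^N=R_{12}$.

We check that $\eps^N$ splits $\Psi\cup N$. For a subset of $\Psi\cup N$, consider the spans of its positive and its negative part under $\eps^N$. The sum of their dimensions is $\rk\Psi$ for $\Psi$, and $\rk\Psi+1$ for $\Psi\cup N_j$ with $j=1,2$. So it is at most $\rk\Psi+2$ for $\Psi\cup N_1\cup N_2$, and this set is split. Now let $\gamma\in N_0$. On $\Psi^\perp$ the forms in $N_j$ are positive multiples of each other, and $\eps=F$ on $N$. Evaluating the combination of Lemma \ref{lem:cones}(b) on $F^{N_1}$ and on $F^{N_2}$ shows that $\eps_\gamma=\eps_\alpha$ for all $\alpha\in N_1\cup N_2$. Adding $\gamma$ therefore changes neither span, as required.

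Every generic $b\in c$ thus determines a state $w(b)=(F^N,d,\eps^N)\in I(z)$ with $b\in d$. Consider those that agree with $v$ on $N_1$ and with $v'$ on $N_2$. They are upper bounds of $v$ and $v'$, and $w(a)$ is one of them. There are finitely many, because $\Psi\cup N_1\cup N_2$ spans $\Psi\cup N$. Let $w$ be minimal among them. We show that $w\le u$ for every upper bound $u$ of $v$ and $v'$.

Take $f_j\in F^{N_j}$ and put $w_j=w(a-tf_j)$ for generic $t>0$. Then $w_j$ agrees with $w(a)$ on $N_j$, so $v\le w_1$ and $v'\le w_2$. For $\alpha\in N\setminus N_j$ and large $t$, the local state of $w_j$ is below any given element of $I(z_\alpha)\setminus\{z_\alpha\}$. By $(*)$ we can fix $t$ so that $w_1$ and $w_2$ are common lower bounds of $w$ and $u$. Lemma \ref{lem:chains} and Zorn's lemma give a maximal common lower bound $m\ge w_1$. The set $S(w_1,m)\subseteq S(w_1,w)$ is finite, so $m$ has cone $F^N$ and signs $\eps^N$. By Lemma \ref{lem:stratum}, $m\ge w_2$. Now $v,v'\le m\le w$, so $m=w$ by minimality. Hence $w\le u$.
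\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Let $\B$ be strongly simplicial, and let $L$ be the set of common lower bounds of a nonempty family in $I(x)$. By Lemma \ref{lem:chains}, every element of $L$ is below a maximal one. By Lemma \ref{lem:stratum}, there is at most one maximal element for each pair $(F,\eps)$, so there are finitely many. We must show that there is only one.

Otherwise the set $L'$ of elements below two distinct maximal elements contains $x$. Since there are finitely many maximal elements, a chain in $L'$ is below a fixed pair of them. By Lemma \ref{lem:chains}, $L'$ therefore has a maximal element $z$, with $z<m$ and $z<m'$ for distinct maximal $m,m'\in L$. Use Lemma \ref{lem:germ}(b) to work in $I(z)$. Lemma \ref{lem:local} gives $z<v\le m$ and $z<v'\le m'$ having a join. This join is below every member of the family, so it lies in $L$, below some maximal $m''$. If $m''\ne m$, then $v\in L'$. If $m''=m$, then $v'\in L'$. Both contradict the choice of $z$.

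So every nonempty family has a meet. As $I(x)$ has a greatest element, it is a complete lattice.

Conversely, let $\Theta$ be a flat of rank two with at least three elements, and let $c$ be a chamber of $\B_\Theta$ that is not a triangle. By tightness $c$ has two walls with the same direction $\alpha$. Let $z=(F,c,\eps)$ with $Z(F)=\Theta$ and $\eps=+$. Let $G$ be a cone of $\Theta$ with $Z(G)=\{\alpha\}$, and let $d$ be the strip between the two walls. The states $u_\pm=(F\circ(\pm G),d,\eps^{\{\alpha\}})$ are above the crossings of both walls. The set $S(z,u_+)\cap S(z,u_-)$ consists of the hyperplanes of direction $\alpha$. So a meet of $u_+$ and $u_-$ would have to be $(F,c,\eps^{\{\alpha\}})$. This is not a state, because $\eps^{\{\alpha\}}$ does not split $\Theta$.
\end{proof}

\subsection{Normal forms}

Write $\arr xy$ for the arrow $x\to y$. Let $\mathcal C$ be the category generated by these arrows, composed from left to right, with relations
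\[
\arr xx=1,\qquad \arr xy\arr yz=\arr xz\quad\text{if }S(x,y)\cap S(y,z)=\emptyset .
\]
We write $\Delta$ for any arrow $\arr x{\bar x}$. If $\B$ is strongly simplicial, Lemma \ref{lem:germ} and Theorem \ref{thm:lattice} say that $\mathcal C$ is a Garside category with Garside map $\Delta$, in the language of \cite{Gar}. Our intervals have infinite chains, so we give the standard argument in a form that needs no length function.

\begin{prop}\label{prop:aspherical}
Let $\B$ be strongly simplicial. Then every component of $K$ is aspherical. Two paths of arrows are homotopic in $K$, with fixed endpoints, if and only if they are equal in $\mathcal C$.
\end{prop}

\begin{proof}
Write $\wedge_y$ for the meet in $I(y)$. We define the \emph{head} and the \emph{tail} of a path. The empty path at $x$ has head $x$ and empty tail. For $\pi=\arr xy\pi'$ put
\[
\hd\pi=\bar x\wedge_y\hd\pi',\qquad \tl\pi=\arr{\hd\pi}{\hd\pi'}\,\tl\pi'.
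\]
By Lemma \ref{lem:germ}, $\hd\pi$ lies above $y$ in $I(x)$. By induction on the length, in $\mathcal C$ we have
\begin{equation}\label{eq:head}
\pi=\arr x{\hd\pi}\,\tl\pi,\qquad \pi'=\arr y{\hd\pi}\,\tl\pi .
\end{equation}

Head and tail are well defined on $\mathcal C$. By the recursion it suffices to check a relation at the start of a path, and this is clear for $\arr xx=1$. Let $\pi=\arr xy\arr yz\pi''$ with $S(x,y)\cap S(y,z)=\emptyset$. Put $h''=\hd\pi''$, $h'=\bar y\wedge_zh''$ and $h=\bar x\wedge_yh'$. Both $\bar x$ and $h'$ lie between $z$ and $\bar y$, where $I(y)$ and $I(z)$ agree. So $h=\bar x\wedge_zh''$ and $\arr h{h'}\arr{h'}{h''}=\arr h{h''}$, as required. The second equation in \eqref{eq:head} now shows that $\mathcal C$ is left cancellative.

Fix a state $o$. Let $X(o)$ be the $\Delta$-complex with simplices $(x_0,\dots,x_k;\pi)$, where $(x_0,\dots,x_k)$ is a simplex of $K$ and $\pi\in\mathcal C(x_k,o)$. The vertices of this simplex are the morphisms $\pi_j=\arr{x_j}{x_k}\pi$. Sequences with consecutive repetitions will denote degenerate simplices. We show that $X(o)$ is contractible.

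The heads $h_j=\hd\pi_j=\bar x_j\wedge_{x_k}\hd\pi$ satisfy $h_0\le\dots\le h_k$ in $I(x_k)$, and $\tl\pi_j=\arr{h_j}{h_k}\tl\pi$. So $\tl$ is a simplicial self-map of $X(o)$. Since $h_j\le\bar x_j$, the sets $S(x_j,x_k)$ and $S(x_k,h_j)$ are disjoint. Therefore
\[
(\pi_j,\dots,\pi_k,\ \tl\pi_0,\dots,\tl\pi_j),\qquad 0\le j\le k,
\]
are vertex sequences of simplices. They form the usual triangulation of a prism, compatibly with faces, and so $\tl$ is homotopic to the identity. The tail of a product of $m\ge1$ arrows is a product of $m-1$ arrows. Hence a power of $\tl$ maps any given finite subcomplex to the vertex $1_o$, and $X(o)$ is contractible.

For every arrow we have $\arr xy\arr y{\bar x}=\Delta$, and hence $\arr xy\Delta=\Delta\arr{\bar x}{\bar y}$. So $\pi\Delta=\Delta\bar\pi$ for all morphisms $\pi$, and right multiplication by $\Delta$ is injective. Let $Q(x)$ be the increasing union of
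\[
\mathcal C(x,o)\to\mathcal C(x,\bar o)\to\mathcal C(x,o)\to\cdots
\]
under these maps. Left multiplication by $\arr xy$ is an injection $Q(y)\to Q(x)$. It is onto because $\pi\Delta=\arr xy\arr y{\bar x}\bar\pi$. The sets $Q(x)$ are thus the fibres of a covering of the component of $o$ in $K$. Its total space is an increasing union of copies of $X(o)$ and $X(\bar o)$, so it is contractible. It is therefore the universal cover. The last assertion holds because $\mathcal C(x,o)$ injects into $Q(x)$.
\end{proof}

\subsection{The retraction}

In this subsection $\B$ is any grid. For local states $u=(p,e)\to v=(q,e')$, put $\delta(u,v)=\pm$ if $p$ or $q$ is $\pm\infty$, and $\delta(u,v)=ee'\sgn(q-p)$ if both are gaps. This vanishes only when $p$ and $q$ are the same gap. It is never negative for pairs $u\le v$ on the chains \eqref{eq:finite} and \eqref{eq:infinite}, and never positive on their mirror images.

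So for a simplex $\tau=(x_0,\dots,x_k)$ and a direction $\alpha$, the nonzero values among the $\delta((x_j)_\alpha,(x_{j'})_\alpha)$, $j\le j'$, all agree. Call their common value $\delta_\alpha(\tau)$. If there are none, put $\delta_\alpha(\tau)=0$; then all vertices of $\tau$ have the same gap $p_\alpha(\tau)$. For a face $\tau'$ of $\tau$ we have $\delta_\alpha(\tau')\in\{0,\delta_\alpha(\tau)\}$.

\begin{lemma}\label{lem:direction}
For each simplex $\tau$ there is $b\in V$ with $\delta_\alpha(\tau)\alpha(b)>0$ whenever $\delta_\alpha(\tau)\ne0$.
\end{lemma}

\begin{proof}
Write $x_j=(F_j,c_j,\eps_j)$. We solve the inequalities for the directions in a nonempty flat $\Psi$, by induction on its rank. The components of $\Psi$ can be treated separately, so assume there is only one.

Suppose some $F_j$ does not vanish on $\Psi$. Outside $Z(F_j)$ we have $\delta(\tau)=F_j$. Take a vector in $F_j$ and add a small solution for the smaller flat $\Psi\cap Z(F_j)$.

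Otherwise every $\eps_j$ is constant on $\Psi$. By \eqref{eq:finite}, there is an index $m$ such that this constant equals that of $\eps_0$ exactly for $j\le m$. If $\alpha\in\Psi$ and $\delta_\alpha(\tau)=+$, the gaps of the vertices satisfy
\[
p_{m+1}\le\dots\le p_k\le p_0\le\dots\le p_m
\]
and are not all equal. If $\delta_\alpha(\tau)=-$, the inequalities are reversed. Choose $a_j\in c_j$ and put $a_{k+1}=a_0$. Then $b=a_m-a_{m+1}$ is a solution.
\end{proof}

\begin{prop}\label{prop:retract}
There are a map $\iota$ from the order complex of $\Sal(\B)$ to $K$ and a map $r:K\to M(\B)$ such that $r\iota$ is homotopic to the equivalence $s$ of Proposition \ref{prop:sal}.
\end{prop}

\begin{proof}
For a simplex $\tau$ of $K$, let $\Omega(\tau)$ be the set of points $a+\ii b$ such that
\[
\alpha(a)\in p_\alpha(\tau)\ \text{ if }\delta_\alpha(\tau)=0,\qquad \delta_\alpha(\tau)\alpha(b)>0\ \text{ otherwise}.
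\]
It is a convex subset of $M(\B)$. For a flag of faces $\tau_0\subset\dots\subset\tau_m$, the sets $\Omega(\tau_j)$ have a common point: take $a$ in the chamber of a vertex of $\tau_0$, and $b$ from Lemma \ref{lem:direction} for $\tau_m$. Flags are the vertices of the second barycentric subdivision of $K$. Send each flag to such a point and extend affinely. The flags in one simplex of the subdivision share a member $\tau$, so that simplex is sent into $\Omega(\tau)$. This defines $r$. It maps each simplex of $K$ into the union of the sets $\Omega(\tau')$ over its faces $\tau'$.

For $[E,C]\in\Sal(\B)$, order the chambers $D\ge E$ by inclusion of the sets $S(C,D)$. The order complex of this poset is a subcomplex $K(E,C)$ of $K$. It is a cone with apex $C$. If $[E',C']\le[E,C]$, then $S(C,D)=S(C,C')\sqcup S(C',D)$ for all chambers $D\ge E'$, so $K(E',C')\subseteq K(E,C)$. The carrier lemma gives a map $\iota$ that sends each chain with greatest element $[E,C]$ into $K(E,C)$.

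It remains to find a common carrier for $r\iota$ and $s$. Given $[E,C]$, define $W_\alpha\subseteq\C$ as follows. If $\alpha(E)$ lies in a gap $p$, put $W_\alpha=p+\ii\R$. If $\alpha(E)=\{l\}$ with $l\in\Sigma_\alpha$, let $p,p'$ be the gaps next to $l$, let $\delta_\alpha$ be the sign of $\alpha(a_E-a_C)$, and put
\[
W_\alpha=\bigl((p\cup p')+\ii\R\bigr)\cup\{\zeta:\delta_\alpha\operatorname{Im}\zeta>0\}.
\]
Let $W(E,C)\subseteq M(\B)$ be the set of points that every $\alpha$ maps into $W_\alpha$. These sets increase with $[E,C]$. Translation by $\ii t(a_E-a_C)$, $t\ge0$, maps $W(E,C)$ into itself. For large $t$ it moves any given compact subset into the convex subset where all the inequalities $\delta_\alpha\operatorname{Im}\alpha>0$ hold. So $W(E,C)$ is weakly contractible.

Let $\tau$ be a simplex of $K(E,C)$. In a direction of the first kind, all its vertices have gap $p$. In a direction of the second kind, their gaps are $p$ or $p'$, and $\delta_\alpha(\tau)\in\{0,\delta_\alpha\}$. Hence $\Omega(\tau)\subseteq W(E,C)$, and $W$ carries $r\iota$.

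Finally, let $a+\ii b$ be the image under $s$ of an interior point of a chain of elements $[E_j,C_j]\le[E,C]$. Then $a$ lies in the largest face $E_j$, and $E_j\ge E$. So $\alpha(a)$ lies in one of the gaps named above, unless $\alpha(a)=l$. In that case all $E_j$ lie in $\{\alpha=l\}$, and all $C_j$ are on the same side of it as $C$. Then $\delta_\alpha\alpha(b)>0$. So $W$ also carries $s$, and $r\iota\simeq s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first two assertions are Propositions \ref{prop:aspherical} and \ref{prop:retract}. For $k\ge2$ the identity of $\pi_k(M(\B))$ thus factors through $\pi_k(K)=0$. If $\A$ is a strongly simplicial toric arrangement, then $M(\A)$ is covered by the aspherical space $M(\Al)$.
\end{proof}

\section{The fundamental group}\label{sec:fg}

The \emph{Salvetti graph} of $\Al$ has the chambers as vertices, and one directed edge from each chamber to each of its neighbours. A path in it is \emph{positive} if it follows the directions of the edges. A positive path is \emph{minimal} if it crosses no hyperplane twice. The generators in the presentation of \cite{dD} are images of paths in this graph.

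\begin{thm}\label{thm:group}
Let $\A$ be a strongly simplicial toric arrangement in a torus of dimension $n$.
\begin{enumerate}[(a)]
\item The toric Salvetti complex of \cite{dD} is a finite classifying space for $\pi_1(M(\A))$. This group is torsion free of cohomological dimension $n$.
\item Two positive paths in the Salvetti graph are homotopic in $M(\Al)$, with fixed endpoints, if and only if they are related by a sequence of replacements of one minimal subpath by another with the same endpoints.
\item The word problem in $\pi_1(M(\A))$ is solvable.
\end{enumerate}
\end{thm}

\begin{proof}
(a) By \cite{dD}, the toric Salvetti complex is a finite $n$-dimensional deformation retract of $M(\A)$, and $\pi_1(M(\A))$ contains $\Z^n$. Now apply Theorem \ref{thm:main}.

(b) Up to homotopy, $\iota$ sends the edge from $C$ to $C'$ to the arrow $\arr C{C'}$. A minimal path from $C$ to $D$ is then sent to $\arr CD$. By Propositions \ref{prop:aspherical} and \ref{prop:retract}, two positive paths are homotopic if and only if their images are equal in $\mathcal C$. The relations of $\mathcal C$ preserve the sum of the cardinalities $|S(x_{j-1},x_j)|$ along a path, and here this sum is finite. By Lemma \ref{lem:germ}(c), every path in a sequence of relations between the two images consists of chambers. Replacing each arrow by a minimal path gives the claim.

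(c) Represent a word by a loop in the quotient of the Salvetti graph by $\Z^n$, and lift it. If the lift is not closed, the word is nontrivial. If it is closed, we must decide whether its image under $\iota$ is null-homotopic in $K$. In the fundamental groupoid of $K$ we have $\arr xy^{-1}=\arr y{\bar x}\Delta^{-1}$. Using $\pi\Delta=\Delta\bar\pi$, we rewrite the loop as $\pi\Delta^{-m}$, where $\pi$ is a path of arrows. By Proposition \ref{prop:aspherical} it is trivial exactly when $\pi=\Delta^m$ in $\mathcal C$.

By \eqref{eq:head}, two paths with the same source are equal in $\mathcal C$ if and only if their heads agree and their tails are equal. Tails are shorter, so it suffices to compute meets. The deck group acts on the numbers of the gaps by translations, and it has finitely many orbits on the chambers of each $(\Al)_\Psi$. These chambers thus form a finite union of cosets of a subgroup of $\Z^\Psi$. By \eqref{eq:finite} and \eqref{eq:infinite}, the set of states, the relation $\to$ and the orders of the intervals are then definable in $(\Z,+,<)$. So is the relation $w=y\wedge_xy'$. The first-order theory of $(\Z,+,<)$ is decidable by Presburger's theorem, so meets can be computed.
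\end{proof}

\begin{rem}
Proposition \ref{prop:retract} holds for every grid, so asphericity of $K$ always implies that of the complement. For a simplicial arrangement that is not strongly simplicial, such as Example \ref{ex:not}, Theorem \ref{thm:lattice} shows that the lattice property fails. Our argument does not decide whether such arrangements are $K(\pi,1)$.
\end{rem}

\end{document}
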